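\documentclass[10pt]{article}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^3}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
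\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\Zb}{\bar Z}
\newcommand{\go}{\rightsquigarrow}

\begin{document}
\title{Small-time global controllability of the Ericksen--Leslie system by a localized body couple}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}\ \ {\small We consider the three-dimensional Ericksen--Leslie system on a flat torus, with arbitrary positive Frank constants and arbitrary strictly dissipative Leslie coefficients obeying Parodi's relation. The only control is a couple acting on the director in an arbitrarily small open set, and no body force is applied. We prove that a smooth state can be steered exactly onto a smooth free trajectory, in any given time, if and only if the two have the same total momentum and homotopic directors. There is no smallness assumption. The controlled solution is strong, so that no defect forms during the transfer. The proof carries a homotopy along a return flow and generates the missing forces by loops of the director and by Reynolds stresses. The last error is removed by an iteration which rests on analyticity in place of a Carleman estimate.}

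\section{Introduction}
A nematic liquid crystal is a fluid whose elongated molecules share a local orientation. This orientation is described by a unit vector field, the director. In the hydrodynamic theory of Ericksen \cite{Er} and Leslie \cite{Le}, the flow transports and turns the director, while distortions and rotations of the director exert stresses on the fluid. An external field which turns the molecules therefore also sets the fluid in motion. This effect is known as backflow.

It is natural to ask how much can be achieved by turning the molecules in a small region only. The director has to stay on the unit sphere, so the question is one of controllability under a state constraint, and the constraint has nontrivial topology. We give a complete answer for smooth periodic data and the general three-dimensional model. Momentum and homotopy class are the only obstructions to global exact controllability to trajectories, however short the time.

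\subsection{Setting of the problem}
Let $\T=\R^3/(L\mathbb Z)^3$ with $L>0$, and let $\omega\subset\T$ be a nonempty open set. The velocity $u$, the pressure $p$ and the director $n$ satisfy
\begin{equation}\label{EL}
\left\{\begin{aligned}
&u_t+u\cdot\nabla u+\nabla p=\Div(\sigma^E+\sigma^L),\quad \Div u=0,&&\text{in }(0,T)\times\T,\\
&n\times(\gamma_1N+\gamma_2An-h-g)=0,\quad |n|=1,&&\text{in }(0,T)\times\T,\\
&(u,n)|_{t=0}=(u_0,n_0),&&\text{in }\T.
\end{aligned}\right.
\end{equation}
The control $g$ is supported in $\omega$, and $n\times g$ is the applied couple. We write $(\nabla u)_{ij}=\partial_ju_i$ and $(\Div\sigma)_i=\partial_j\sigma_{ij}$. The matrices $A$ and $\Omega$ are the symmetric and skew parts of $\nabla u$, and $N=n_t+u\cdot\nabla n-\Omega n$. The Oseen--Frank energy density is
\[
W(n,\nabla n)=\frac{K_1}2(\Div n)^2+\frac{K_2}2(n\cdot\curl n+\kappa)^2+\frac{K_3}2|n\times\curl n|^2,
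\]
where $K_1,K_2,K_3>0$ and $\kappa\in\R$. We omit the saddle-splay term, which on $\T$ only changes the pressure. The molecular field and the stresses are
\begin{gather*}
h=\Div\frac{\partial W}{\partial\nabla n}-\frac{\partial W}{\partial n},\qquad
\sigma^E=-(\nabla n)^{\mathsf T}\frac{\partial W}{\partial\nabla n},\\
\sigma^L=\alpha_1(n\cdot An)\,n\otimes n+\alpha_2N\otimes n+\alpha_3n\otimes N+\alpha_4A+\alpha_5An\otimes n+\alpha_6n\otimes An .
\end{gather*}
We impose the usual relations, including that of Parodi,
\begin{equation}\label{parodi}
\gamma_1=\alpha_3-\alpha_2>0,\qquad \gamma_2=\alpha_6-\alpha_5=\alpha_2+\alpha_3 .
\end{equation}
We also assume that the dissipation is strictly positive. With $\beta_1=\alpha_1+\gamma_2^2/\gamma_1$ and $\beta_2=\alpha_5+\alpha_6-\gamma_2^2/\gamma_1$, this means that
\begin{equation}\label{diss}
\alpha_4|A|^2+\beta_1(n\cdot An)^2+\beta_2|An|^2>0
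\end{equation}
for all unit vectors $n$ and all symmetric traceless $A\ne0$. Nothing else is required of the coefficients. Given a solution $(\bar u,\bar n)$ with $g=0$, we look for a control such that $(u,n)(T)=(\bar u,\bar n)(T)$.

\subsection{Previous results and main difficulties}
Local well-posedness in the presence of the full Leslie stress rests on a cancellation between the two equations, see \cite{WZZ,WW}. Smooth solutions of the simplified three-dimensional model can blow up \cite{HLLW}. Work on control has dealt with simplified models. Optimal boundary control in two dimensions is studied in \cite{CRW}. The closest work on controllability is the recent preprint \cite{Dir}. It also acts through the director, in a simplified model whose coupling terms are $\Delta\theta\nabla\theta$ and $v\cdot\nabla\theta$, and it linearizes around a return trajectory issued from rest. We know of no controllability result for the general system \eqref{EL}, even a local one with controls in both equations.

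For geometric equations without a fluid, Coron and Xiang \cite{CX} studied global controllability of the harmonic map heat flow on a circle. Coron, Krieger and Xiang \cite{CKX} showed that homotopy is the only obstruction for wave maps on a circle. A local result for the Landau--Lifshitz--Gilbert equation is given in \cite{JT}.

Global results for Newtonian fluids go back to the return method of Coron \cite{Co}, see \cite{CF,Gl,CMS}, and to the saturation method of Agrachev and Sarychev \cite{AS}, see \cite{GHM}. Buffe, Duca and Parada \cite{BDP} have recently combined the two with localized forces on the torus, and Huang, Liu and Zhuo \cite{HLZ} have treated no-slip walls.

Our starting point is the work of Tao and Yang \cite{TY} on a chemotaxis--fluid system with nonnegative densities. They attach to each particle of the return flow a clock $H$, which runs from $0$ to $1$ and advances only in the control region. The density carried by the particle is the convex combination, with weights $1-H$ and $H$, of its initial and target values. Large data are thus transferred without leaving the constraint set. We use this idea with a homotopy in place of the segment.

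Three further difficulties arise for \eqref{EL}. First, a return flow has to be driven by a force, and no force is available. Second, the linearized system need not be controllable, even approximately (Remark~\ref{rem:lin}). Third, viscosity and elasticity are anisotropic, with coefficients depending on $n$, and the equations are coupled at the highest order. The Carleman estimates for the heat and Stokes operators do not apply to such a system.

\subsection{Notations and reference trajectories}
Throughout, $k\ge3$ is an arbitrary fixed integer. We fix balls $\omega_0\Subset\omega_1\Subset\omega_2\Subset\omega$ and take their common center as the origin. The Leray projection $\PP$ preserves the mean, and $\bP(f,\phi)=(\PP f,\phi)$. We denote by $H^m_\sigma$ the divergence-free fields in $H^m(\T)$ and put
\[
X^m=H^m_\sigma\times H^{m+1}(\T;\R^3),
\]
with norm $\|\cdot\|_m$. For a compact interval $I$, let
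\[
\EE(I)=H^1(I;X^{k-1})\cap L^2(I;X^{k+1})\subset C(I;X^k),\qquad
[R]_\eps=\|R\|_{L^\infty X^k}+\eps^{1/2}\|R\|_{L^2X^{k+1}},
\]
and $[R]=[R]_1$. The space of fields in $C_c^\infty(\omega_0;\R^3)$ with zero mean is denoted by $\cD$. By the Poincar\'e lemma with compact supports, its elements are exactly the fields $\Div\Gamma$ with $\Gamma\in C_c^\infty(\omega_0;\R^{3\times3})$.

\begin{definition}
A \emph{state} is a pair $(u,n)$ of smooth fields on $\T$ with $\Div u=0$ and $|n|=1$. Two states $(u_0,n_0)$ and $(u_1,n_1)$ are \emph{compatible} if
\[
\int_{\T}u_0=\int_{\T}u_1\qquad\text{and}\qquad n_0,n_1:\T\to\mathbb S^2\text{ are homotopic}.
\]
A \emph{reference trajectory} is a smooth solution of \eqref{EL} on $[0,T]\times\T$ with $g=0$. A solution of \eqref{EL} is \emph{strong} if
\begin{equation}\label{strong}
(u,n)\in C([0,T];X^k)\cap L^2(0,T;X^{k+1})\cap W^{1,1}(0,T;X^{k-1}).
\end{equation}
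\end{definition}

\subsection{Main results}
\begin{theorem}\label{thm:app}
Let $T,\delta>0$, and let $(u_0,n_0)$ and $(u_1,n_1)$ be compatible states. There is $g\in C_c^\infty((0,T)\times\omega)$ for which \eqref{EL} has a smooth solution on $[0,T]$ with
\[
\|u(T)-u_1\|_{H^k}+\|n(T)-n_1\|_{H^{k+1}}\le\delta .
\]
\end{theorem}

\begin{theorem}\label{thm:ex}
Let $T>0$, let $(\bar u,\bar n)$ be a reference trajectory, and let $(u_0,n_0)$ be a state. The following are equivalent.
\begin{enumerate}
\item[(a)] The states $(u_0,n_0)$ and $(\bar u,\bar n)(0)$ are compatible.
\item[(b)] There are a control $g\in L^1(0,T;H^{k+1})$ supported in $\overline{\omega_2}$ and a strong solution of \eqref{EL} such that $(u,n)(T)=(\bar u,\bar n)(T)$.
\end{enumerate}
In (b) one can arrange that $g\cdot n=0$ and that, for some $T_1<T$, the control and the solution are smooth on $[0,T_1)$, while $g=0$ and $(u,n)=(\bar u,\bar n)$ on $[T_1,T]$.
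\end{theorem}

\begin{corollary}\label{cor}
Let $D\subset\R^3$ be a smooth bounded convex domain, $T>0$ and $e\in\mathbb S^2$. Let $u_0,n_0$ be smooth on $\overline D$, with $\Div u_0=0$ and $|n_0|=1$. For a suitable choice of the boundary values of $(u,n)$, the equations \eqref{EL} with $g=0$ have a strong solution in $(0,T)\times D$ with $(u,n)(T)=(0,e)$.
\end{corollary}

\begin{remark}
By Pontryagin's theorem \cite{Po}, the class of $n_0$ is determined by its degrees on the three coordinate two-tori and by an invariant of Hopf type. A state can thus be brought to uniformly aligned rest exactly when its momentum, its three degrees and its Hopf invariant vanish.
\end{remark}

\begin{remark}
An applied field $\mathbf H$ acts on the director through a multiple of $(\mathbf H\cdot n)\mathbf H$, so integrability of $g$ in time corresponds to square integrability of $\mathbf H$. Indeed, let $\chi\in C_c^\infty(\omega)$ equal one on $\omega_2$ and put $a(t)=\|g(t)\|_{H^{k+1}}^{1/2}$. Set $\mathbf H=a\chi n+g/a$, with $\mathbf H=0$ when $a=0$. Then $\mathbf H\in L^2(0,T;H^{k+1})$ and $n\times(\mathbf H\cdot n)\mathbf H=n\times g$. Maxwell's equations and the force due to field gradients are not part of our model.
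\end{remark}

\begin{remark}\label{rem:lin}
Linearize \eqref{EL} at $(0,e_3)$. The horizontal block of $\sigma^L$ reduces to that of $\alpha_4A$, and $\Div\sigma^E=-\nabla W-(\nabla n)^{\mathsf T}h$ reduces to a gradient. The $x_3$-average of the horizontal velocity therefore solves the free two-dimensional Stokes equations, whatever $g$ is. Even near rest, Theorem~\ref{thm:ex} is a nonlinear effect.
\end{remark}

\begin{remark}
We do not treat uncontrolled walls, and we do not claim that the exact control is bounded near the time $T_1$.
\end{remark}

\paragraph{Main ideas of the proof.}
We write $n=q/|q|$ and give $|q|$ a diffusion equation of its own. The constraint becomes the open condition $q\neq0$, and the system becomes parabolic (Section~\ref{s2}).

We then manufacture forces (Section~\ref{s3}). When the director runs quickly through a closed loop, backflow adds to the velocity the curl of the vector area of the loop, multiplied by $\gamma_1$. This produces every localized curl. The Reynolds stresses of such fields produce every localized force of zero mean. The limiting arguments here are those of \cite{AS,GHM}.

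With these forces we drive a return flow, and the clock of \cite{TY} serves as the parameter of a homotopy between the two directors. This gives global approximation (Section~\ref{s4}).

For exactness (Section~\ref{s5}) we use the spatial analyticity of the reference. As in \cite{AEWZ,EMZ,PWX}, propagation of smallness yields an impulse for the linearized system which reduces the error by the factor $e^{-1/\tau}$ in time $\tau$. This impulse contains a fictitious force, in the sense of \cite{CL}. We reproduce an impulse of size $\eta$ by the couple alone, with cost $O(\eta^{1/27})$ and error $O(\eta^{10/9})$, in the spirit of the power series method \cite{CC}. An iteration on shrinking time intervals, of the type introduced in \cite{LR}, then converges.

\section{The extended system}\label{s2}
\subsection{Removal of the length constraint}
For $q\in\R^3\setminus\{0\}$ put $n=q/|q|$, $\Pi=I-n\otimes n$ and $\mu(q)=|q|^2/\gamma_1$. If a matrix $M$ has symmetric part $A$ and skew part $\Omega$, let
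\[
B(q)M=|q|\Big(\Omega n-\frac{\gamma_2}{\gamma_1}\Pi An\Big),\qquad
\cV(q)M=\alpha_4A+\beta_1(n\cdot An)\,n\otimes n+\frac{\beta_2}2(An\otimes n+n\otimes An).
\]
The vector $B(q)M$ is orthogonal to $q$. By \eqref{parodi}, the adjoint of $B(q)$ satisfies
\begin{equation}\label{Bstar}
-\mu(q)^{-1}B(q)^*c=|q|^{-1}(\alpha_2\,\Pi c\otimes n+\alpha_3\,n\otimes\Pi c),\qquad c\in\R^3 .
\end{equation}
The director equation says that $N=\gamma_1^{-1}\Pi(h+g-\gamma_2An)$. Inserting this in $\sigma^L$, we obtain
\begin{equation}\label{EL2}
n_t+u\cdot\nabla n=B(n)\nabla u+\gamma_1^{-1}\Pi(h+g),\qquad \sigma^L=\cV(n)\nabla u-B(n)^*(h+g).
\end{equation}

Let $\cH(q)$ be minus the $L^2$ gradient of the functional $q\mapsto\int\big(W(n,\nabla n)+\frac12|\nabla|q||^2\big)$. Put $K_0=\min_iK_i$. The functional does not change if we add to $W$ the divergence $\frac{K_0}2\big(\operatorname{tr}((\nabla n)^2)-(\Div n)^2\big)$. After this addition, the part of $W$ which is quadratic in $\nabla n$ is at least $\frac{K_0}2|\nabla n|^2$. Since $\nabla n=|q|^{-1}\Pi\nabla q$ and $\partial_j|q|=n\cdot\partial_jq$, it follows that
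\begin{equation}\label{H}
\cH(q)=|q|^{-1}\Pi h+(\Delta|q|)\,n=\Div\big(\mathsf K(q)\nabla q\big)+l(q,\nabla q),
\end{equation}
where $\mathsf K(q)$ is symmetric and positive definite on $\R^{3\times3}$. We regard $\sigma^E$ as a function of $(q,\nabla q)$. The functions $B,\cV,\mu^{\pm1},\mathsf K,l,\sigma^E$ are polynomials in $q$, $|q|^{\pm1}$ and $\nabla q$.

The \emph{extended system} for $Z=(u,q)$, with control $c$, is
\begin{equation}\label{ext}
Z_t=\cF(Z)+\cE(q)c,
\end{equation}
where
\[
\cF(Z)=\begin{pmatrix}\PP\Div\big(\cV\nabla u-B^*\cH+\sigma^E-u\otimes u\big)\\ B\nabla u+\mu\cH-u\cdot\nabla q\end{pmatrix},\qquad
\cE(q)c=\begin{pmatrix}-\PP\Div(\mu^{-1}B^*c)\\ c\end{pmatrix}.
\]
For a solution we always require that $q$ has no zero. It is called \emph{free} if $c=0$.

\begin{lemma}\label{lem:lift}
Let $(u,q)$ solve \eqref{ext} in the class \eqref{strong}, with $c\in L^1H^{k+1}$. Then $(u,q/|q|)$ is a strong solution of \eqref{EL} with control $g=\gamma_1|q|^{-1}\Pi c\in L^1H^{k+1}$. Conversely, every reference trajectory is a free solution of \eqref{ext}.
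\end{lemma}
\begin{proof}
Applying $|q|^{-1}\Pi$ to the equation for $q$ and using \eqref{H} gives the first identity of \eqref{EL2}. Moreover, $B(q)^*(\cH+\mu^{-1}c)=B(n)^*(h+g)$, which gives the momentum equation. For the converse, note that $\cH=\Pi h$ when $|q|=1$.
\end{proof}

From now on a \emph{state} is a smooth pair $(u,q)$ with $\Div u=0$ and $q$ nowhere zero. Compatibility refers to homotopy in $\R^3\setminus\{0\}$. Solutions of \eqref{ext} conserve $\int u$ and the homotopy class of $q$.

Put $\cK_q\varphi=\Div(\mathsf K(q)\nabla\varphi)$. Then $\cF(Z)=\cA(q)Z+\cB(Z)$, where
\[
\cA(q)\binom v\varphi=\binom{\PP\Div(\cV\nabla v-B^*\cK_q\varphi)}{B\nabla v+\mu\cK_q\varphi},\qquad
\cB(Z)=\binom{\PP\Div(\sigma^E-B^*l-u\otimes u)}{\mu l-u\cdot\nabla q}.
\]
The spaces $H^k$ and $H^{k+1}$ are Banach algebras. Hence $\cA$, $\cB$ and $\cE$ are real analytic on the open subset of $X^k$ where $q$ has no zero. They take values in $\mathrm{L}(X^{k+1},X^{k-1})$, $X^{k-1}$ and $\mathrm{L}(H^{k+1},X^k)$, respectively. For a smooth path of states $Z(t)$, set
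\[
\cN(R)=\cF(Z+R)-\cF(Z)-\cF'(Z)R .
\]
Taylor's formula for $\cA$ and $\cB$ shows that, for $0<\eps\le1$ and $R,R'$ small in $L^\infty X^k$,
\begin{equation}\label{quad}
\eps^{1/2}\|\cN(R)-\cN(R')\|_{L^2X^{k-1}}\le C\big([R]_\eps+[R']_\eps\big)[R-R']_\eps .
\end{equation}

\subsection{Linear estimates}
\begin{lemma}\label{lem:gard}
Let $Z=(u,q)\in\EE(I)$, with $q$ nowhere zero. There are $\gamma,C>0$ and scalar products $\langle\cdot,\cdot\rangle_t$ on $X^k$, smooth in $t$ and uniformly equivalent to the usual one, such that
\begin{align}
|\langle F,R\rangle_t|&\le C\|F\|_{k-1}\|R\|_{k+1},\label{g1}\\
\langle\cF'(Z(t))R,R\rangle_t&\le-\gamma\|R\|_{k+1}^2+C\big(1+\|Z(t)\|_{k+1}^2\big)\|R\|_k^2,\label{g2}\\
|\langle\bP(V\cdot\nabla R),R\rangle_t|&\le C\|V\|_{C^{k+1}}\|R\|_k^2\label{g3}
\end{align}
for $R\in X^{k+1}$, $F\in X^{k-1}$ and smooth divergence-free $V$.
\end{lemma}
\begin{proof}
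Suppose first that $q$ is smooth. For $R=(v,\varphi)$ and $R'=(v',\varphi')$, define
\[
(R,R')_t=(v,v')_{L^2}+(\varphi,\varphi'-\cK_q\varphi')_{L^2},\qquad
\langle R,R'\rangle_t=\sum_{|\alpha|\le k}(\partial^\alpha R,\partial^\alpha R')_t .
\]
The first form is a scalar product on $X^0$ and is bounded on $X^{-1}\times X^1$. This gives \eqref{g1}. In $(\cA(q)R,R)_t$ the two terms $\pm(B\nabla v,\cK_q\varphi)_{L^2}$ cancel, as in \cite{WZZ}, so that
\[
(\cA(q)R,R)_t=-(\cV\nabla v,\nabla v)_{L^2}-(\mu\cK_q\varphi,\cK_q\varphi)_{L^2}+(B\nabla v+\mu\cK_q\varphi,\varphi)_{L^2}.
\]
The first term controls $\|\nabla v\|_{L^2}^2$, by \eqref{diss} and Korn's identity. Two integrations by parts give
\begin{equation}\label{ell}
(\cK_q\varphi,\Delta\varphi)_{L^2}\ge C^{-1}\|\nabla^2\varphi\|_{L^2}^2-C\|\nabla\varphi\|_{L^2}^2 .
\end{equation}
Hence the second term controls $\|\nabla^2\varphi\|_{L^2}^2$ up to $C\|R\|_0^2$. For $|\alpha|\le k$, the commutator $[\partial^\alpha,\cA(q)]$ maps $X^k$ to $X^{-1}$. Young's inequality now yields
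\[
\langle\cA(q)R,R\rangle_t\le-3\gamma\|R\|_{k+1}^2+C\|R\|_k^2 .
\]
Estimate \eqref{g3} follows from an integration by parts and the symmetry of $\mathsf K$.

The number $\gamma$ and the constant in \eqref{g1} depend only on $\min|q|$ and $\sup_t\|q\|_{C^1}$. For a general $q\in C(I;H^{k+1})$, we use the scalar products of a smooth $\tilde q$. We take $\tilde q$ so close to $q$ that $\cA(q)-\cA(\tilde q)$ contributes at most $\gamma\|R\|_{k+1}^2$. Finally,
\[
\|\cF'(Z)R-\cA(q)R\|_{k-1}=\|(\cA'(q)\varphi)Z+\cB'(Z)R\|_{k-1}\le C(1+\|Z\|_{k+1})\|R\|_k,
\]
and \eqref{g2} follows from \eqref{g1}.
\end{proof}

The next lemma is also used for the complexified spaces.

\begin{lemma}\label{lem:lin}
Fix scalar products as above and $\gamma'>0$. Let the operators $\cP(t)$ define a bounded map from $\EE(I)$ to $L^2X^{k-1}$. Assume that
\begin{equation}\label{coer}
\operatorname{Re}\langle\cP(t)R,R\rangle_t\le-\gamma'\eps\|R\|_{k+1}^2+M(t)\|R\|_k^2,
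\end{equation}
with $0<\eps\le1$ and $M\in L^1(I)$. For $R_0\in X^k$ and $F_1,F_2\in L^2X^{k-1}$, the equation $R_t=\cP R+F_1+F_2$ has a unique solution in $\EE(I)$ with initial value $R_0$, and
\begin{equation}\label{linest}
[R]_\eps\le Ce^{C\|M\|_{L^1}}\big(\|R_0\|_k+\eps^{-1/2}\|F_1\|_{L^2X^{k-1}}+\|F_2\|_{L^1X^k}\big).
\end{equation}
The constant $C$ does not depend on $\eps$ or $\cP$, and it can be kept on subintervals of $I$.
\end{lemma}
\begin{proof}
For $R\in\EE(I)$ we have $\frac{\mathrm d}{\mathrm dt}\langle R,R\rangle_t=2\operatorname{Re}\langle R_t,R\rangle_t+O(\|R\|_k^2)$. Thus \eqref{g1}, \eqref{coer} and Gronwall's lemma give \eqref{linest}, and the equation then bounds $R_t$. By \eqref{ell}, the operators $\theta\cP+(1-\theta)\eps\Delta$ satisfy an inequality of the form \eqref{coer}, uniformly in $\theta\in[0,1]$. The problem with $\theta=0$ is solved by Fourier series. The method of continuity gives existence for $\theta=1$.
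\end{proof}

\subsection{Solvability, regularity and analyticity}
On $I=[0,T]$, consider the problem
\begin{equation}\label{par}
Z_t=\cF(Z-J)+\cE(q)c+F+\zeta\cdot\nabla Z,\qquad Z(0)=Z_0,
\end{equation}
with parameters $(Z_0,c,F,J,\zeta)\in X^k\times L^2H^{k+1}\times L^2X^{k-1}\times L^\infty X^{k+1}\times\R^3$.

\begin{lemma}\label{lem:ift}
\begin{enumerate}
\item[(i)] Let $Z\in\EE(I)$ solve \eqref{par} with $J=0$ and $\zeta=0$. For all nearby parameters there is a unique solution near $Z$ in $\EE(I)$, and it depends analytically on them.
\item[(ii)] If, in addition, $Z_0$, $c$ and $F$ are smooth, then $Z$ is smooth.
\item[(iii)] Every state is the initial value of a smooth free solution on some time interval.
\item[(iv)] If $\Zb$ is a smooth free solution on $[0,T]$, there is $C$ such that $\|\partial^\alpha\Zb(t)\|_{k+1}\le C^{|\alpha|+1}\alpha!$ for all $\alpha$ and all $t\in[T/2,T]$.
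\end{enumerate}
\end{lemma}
\begin{proof}
Problem \eqref{par} is an analytic equation with values in $L^2X^{k-1}\times X^k$. Its derivative in $Z$ is an isomorphism, by Lemmas~\ref{lem:gard} and~\ref{lem:lin}. The implicit function theorem gives (i).

For small $y\in\R^3$, the translate $Z(t,x+y)$ is the nearby solution for the translated data. These data depend smoothly on $y$, so all spatial derivatives of $Z$ lie in $\EE(I)$. The equation gives the time derivatives, and (ii) follows.

For (iii), the constant path $Z_0$ solves \eqref{par} with $c=0$ and $F=-\cF(Z_0)$. Replacing $F$ by zero on a short initial interval is a small change in $L^2X^{k-1}$. We apply (i), and then (ii) on that interval.

For (iv) we use Angenent's parameter trick \cite{An}, with $k+1$ in place of $k$. The path $\Zb(t,x+t\zeta)$ solves \eqref{par} with $c=F=J=0$. By (i), it is analytic in $\zeta$ near $0$, with values in $C(I;X^{k+1})$. Its Taylor coefficients are $t^{|\alpha|}\partial^\alpha\Zb/\alpha!$, which proves the bound.
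\end{proof}

\subsection{Time scaling}
The map $\cF$ is quadratic in the velocity. For a divergence-free field $V$,
\begin{equation}\label{shift}
\cF\big(Z+(V,0)\big)=\cF(Z)+\cG(V;Z)-\cQ(V),\qquad \cQ(V)=\big(\PP(V\cdot\nabla V),0\big),
\end{equation}
where $\cG(V;Z)=-\bP(V\cdot\nabla Z)+\cG_0(V;Z)$ is linear in $V$, and
\[
\cG_0(V;Z)=\big(\PP[\Div(\cV(q)\nabla V)-u\cdot\nabla V],\ B(q)\nabla V\big).
\]
For smooth $V$, the map $Z\mapsto\cG_0(V;Z)$ is analytic from $X^k$ to $X^k$ where $q$ has no zero. All our fast limits are instances of the following lemma, in which $s=t/\eps$.

\begin{lemma}\label{lem:fast}
Let $V(s)$ and $w$ be smooth and divergence free, and let $c(s)$ and $F(s)$ be smooth. Consider, for $Y=(u,q)$ and $s\in[0,1]$,
\begin{equation}\label{fast}
Y_s=\cG(V+\sqrt\eps\,w;Y)+\cE(q)c+F+\eps\cF(Y).
\end{equation}
Suppose that a smooth path of states $Y^0$ solves \eqref{fast} with $\eps=0$. For small $\eps>0$ there is a solution $Y\in\EE([0,1])$ with $Y(0)=Y^0(0)$ and $[Y-Y^0]_\eps\le C\sqrt\eps$.
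\end{lemma}
\begin{proof}
The remainder $R=Y-Y^0$ has to solve
\[
R_s=\cP R+\eps\cN(R)+\cN_0(R)+\sqrt\eps\,\cG(w;Y^0)+\eps\cF(Y^0),\qquad R(0)=0 .
\]
Here $\cP$ is the sum of $\eps\cF'(Y^0)$, the transport operator $-\bP((V+\sqrt\eps w)\cdot\nabla)$, and an operator uniformly bounded on $X^k$. The term $\cN_0$ is the quadratic Taylor remainder of $\cG_0+\cE c$, and it maps $X^k$ to $X^k$. By \eqref{g2} and \eqref{g3}, inequality \eqref{coer} holds with a constant $M$ independent of $\eps$.

We use \eqref{linest}, with $F_1=\eps\cN(R)$ and the other terms in $F_2$. By \eqref{quad}, the resulting fixed point map $\mathcal T$ satisfies
\[
[\mathcal T0]_\eps\le C\sqrt\eps,\qquad[\mathcal TR-\mathcal TR']_\eps\le C\big([R]_\eps+[R']_\eps\big)[R-R']_\eps .
\]
For small $\eps$ it is a contraction of the ball of radius $2C\sqrt\eps$.
\end{proof}

\section{Generation of localized forces}\label{s3}
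\subsection{Impulses and chains}
\begin{definition}
Let $Z=(u,q)$ be a state. Let $c\in C_c^\infty((0,1)\times\omega_2)$ be such that $q(s)=q+\int_0^sc$ has no zero. The path
\[
Y^0(s)=Z+\int_0^s\cE(q(s'))c(s')\dd s',\qquad 0\le s\le1,
\]
is an \emph{impulse}, and its \emph{cost} is $\|c\|_{L^1H^{k+1}}$. A \emph{chain} is a finite succession of impulses and smooth free solutions, each starting where the previous one ends. Its cost is the total cost of its impulses. Its \emph{duration} is the total duration of its free parts.
\end{definition}

By \eqref{Bstar}, an impulse increases the velocity by
\begin{equation}\label{incr}
\PP\Div\int_0^1(\alpha_2\,n_s\otimes n+\alpha_3\,n\otimes n_s)\dd s .
\end{equation}
The increment and the cost do not depend on the parametrization. We may therefore describe an impulse by a piecewise smooth path $q(s)$. By Lemma~\ref{lem:ift}, a chain can be restarted, with the same functions $c$ and the same durations, from any state which is close enough in $X^k$. Its endpoint depends continuously on that state.

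\begin{lemma}\label{lem:real}
Let a chain start at $Z_0$, and let $\delta>0$. There is a smooth solution of \eqref{ext} starting at $Z_0$ which consists of one piece for each piece of the chain and has the following properties.
\begin{enumerate}
\item[(i)] Its control is smooth, is supported in $\omega_2$ and vanishes near the ends of each piece. Its $L^1H^{k+1}$ norm is the cost of the chain.
\item[(ii)] Each free piece has the same duration as in the chain, and differs from it by at most $\delta$ in the norm $[\,\cdot\,]$.
\item[(iii)] The other pieces have total duration at most $\delta$ and $L^2X^{k+1}$ norm at most $\delta$. After rescaling time, they differ from the impulses by at most $\delta$ in $L^\infty X^k$.
\end{enumerate}
\end{lemma}
\begin{proof}
For one impulse, use the control $\eps^{-1}c(t/\eps)$ on $[0,\eps]$ and apply Lemma~\ref{lem:fast} with $V=w=0$ and $F=0$. In the time $t$, the $L^2X^{k+1}$ norm of the solution is $O(\sqrt\eps)$. For a chain we go backward from the last piece. Once the controls of the later pieces are fixed, Lemma~\ref{lem:ift}(i) gives an admissible error for their initial state. We then realize the preceding piece with that accuracy. Smoothness follows from Lemma~\ref{lem:ift}(ii).
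\end{proof}

We write $Z_0\go Z_1$ if, for every $\delta>0$, some chain of duration at most $\delta$ leads from $Z_0$ to a state within $\delta$ of $Z_1$ in $X^k$. This relation is closed with respect to the state $Z_1$. It is transitive, by the continuity of endpoints.

\subsection{Closed loops of the director}
Since $\overline{\omega_2}$ is contractible, $n=q/|q|$ can be completed to a smooth orthonormal frame $(\nu_1,\nu_2,n)$ on $\overline{\omega_2}$.

\begin{lemma}\label{lem:loop}
Let $(u,q)$ be a state and $\psi\in C_c^\infty(\omega_1;\R^3)$. There is an impulse from $(u,q)$ to $(u+\curl\psi,q)$. If $\|\psi\|_{H^{k+1}}\le r^3$ and $0<r\le r_0$, its cost can be taken to be at most $Cr$. The constants $r_0$ and $C$ depend only on bounds for $\|q\|_{H^{k+1}}$, $1/\min|q|$ and $\|\nu_i\|_{H^{k+1}(\omega_2)}$.
\end{lemma}
\begin{proof}
It is enough to treat small $\psi$, since an impulse for $\psi/j$ can be repeated $j$ times. We keep $|q|$ fixed and move $n$ along a closed path. Then $\int n\otimes n_s\dd s=-\int n_s\otimes n\dd s$ is skew, and \eqref{incr} equals
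\[
\gamma_1\Div\int n\otimes n_s\dd s=\frac{\gamma_1}2\curl\int n\times n_s\dd s .
\]
So we need a loop with $\int n\times n_s\dd s=2\psi/\gamma_1$.

Take $\chi\in C_c^\infty(\omega_2)$ equal to one on $\omega_1$. Put $m_0=n$ and, for $i=1,2$,
\[
m_i=\cos(r\chi)\,n+\sin(r\chi)\,\nu_i,\qquad \rho_i=\frac{2\,\psi\cdot\nu_i}{\gamma_1\sin r},\qquad
\rho_0=\frac{2\,\psi\cdot n}{\gamma_1}-(\rho_1+\rho_2)\cos r .
\]
Then $\sum_{i=0}^2\rho_im_i=2\psi/\gamma_1$ and $\|\rho_i\|_{H^{k+1}}\le Cr^2$. The functions
\[
r_i^\pm=r\chi\pm\frac{\rho_i}{8\pi r}
\]
are $O(r)$ in $H^{k+1}$, and $2\pi\big((r_i^+)^2-(r_i^-)^2\big)=\rho_i$. Let $\nu=\nu_2$ for $i=0,1$ and $\nu=\nu_1$ for $i=2$, so that $\nu\perp m_i$. Along the circle
\[
s\longmapsto\sqrt{1-(r_i^\pm)^2}\;m_i+r_i^\pm\big(\cos s\;\nu\pm\sin s\;m_i\times\nu\big),\qquad 0\le s\le2\pi,
\]
the integral of $n\times n_s$ is $\pm2\pi(r_i^\pm)^2m_i$.

For each of the six circles, we go from $n$ to its initial point along the normalized segment, run through the circle, and come back along the same segment. The two passages along each segment cancel. The total integral is thus $\sum\rho_im_i$, as required. The path is smooth in $x$ and stationary outside the support of $\chi$. Each of its pieces has length $O(r)$ in $H^{k+1}$.
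\end{proof}

\subsection{Reynolds stresses}
Let $\chi_0(|x|)$ be a smooth radial function, compactly supported in $\omega_1$ and equal to one on $\omega_0$. For $i=1,2,3$ put
\[
a_i=\chi_0(|x|)\,e_i\times x=\curl(\Phi_0e_i),\qquad \Phi_0(x)=\int_{|x|}^\infty\varrho\,\chi_0(\varrho)\dd\varrho .
\]
For $\Gamma\in C_c^\infty(\omega_0;\R^{3\times3})$ and $\lambda>0$, define
\begin{equation}\label{wi}
b_i=\curl(\Gamma e_i),\qquad w_i=\lambda a_i+\frac{b_i}{2\lambda}=\curl\Big(\lambda\Phi_0e_i+\frac{\Gamma e_i}{2\lambda}\Big),\qquad \psi_\Gamma=\frac12\sum_{i}b_i\times a_i .
\end{equation}

\begin{lemma}
With these notations,
\begin{equation}\label{alg}
(\curl\psi_\Gamma,0)-\sum_{i}\cQ(w_i)=(\PP\Div\Gamma,0)-\frac1{4\lambda^2}\sum_i\cQ(b_i).
\end{equation}
\end{lemma}
\begin{proof}
The field $\sum_ia_i\cdot\nabla a_i=-2\chi_0^2x$ is the gradient of a compactly supported radial function. Hence $\sum_i\cQ(a_i)=0$. On the support of $b_i$ we have $a_i=e_i\times x$, so that
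\[
a_i\cdot\nabla b_i+b_i\cdot\nabla a_i=\curl(b_i\times a_i)+2e_i\times b_i,\qquad
e_i\times b_i=\nabla\Gamma_{ii}-\partial_i(\Gamma e_i).
\]
Consequently $\frac12\PP\sum_i(a_i\cdot\nabla b_i+b_i\cdot\nabla a_i)=\curl\psi_\Gamma-\PP\Div\Gamma$. Expanding $\cQ(w_i)$ gives \eqref{alg}.
\end{proof}

Let $\phi\in C_c^\infty(\omega_0;\R^3)$ satisfy $|\phi|<|q|$. The \emph{straight impulse} $q(s)=q+s\phi$ increases the state by
\begin{equation}\label{straight}
\big(\PP\Div\Xi(q,\phi),\ \phi\big),\qquad \Xi(q,\phi)=-\int_0^1\mu(q+s\phi)^{-1}B(q+s\phi)^*\phi\dd s .
\end{equation}
The matrix $\Xi(q,\phi)$ is compactly supported in $\omega_0$.

\begin{proposition}\label{prop:kick}
Let $Z=(u,q)$ be a state, $f\in\cD$, and $\phi\in C_c^\infty(\omega_0;\R^3)$ with $|\phi|<|q|$. Then $Z\go Z+\bP(f,\phi)$.
\end{proposition}
\begin{proof}
Let $w=\curl\psi$ with $\psi\in C_c^\infty(\omega_1)$. By \eqref{shift}, the path $Y(t/\eps)+(\eps^{-1/2}w,0)$ is a free solution if and only if
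\[
Y_s=\cG(\sqrt\eps\,w;Y)-\cQ(w)+\eps\cF(Y).
\]
Lemma~\ref{lem:fast} applies with $Y^0(s)=Z-s\cQ(w)$. We add $\eps^{-1/2}w$ to the velocity by Lemma~\ref{lem:loop}, wait for the time $\eps$, and subtract it again. This chain shows that $Z\go Z-\cQ(w)$.

By transitivity and Lemma~\ref{lem:loop}, we can add the left side of \eqref{alg} to any state. Letting $\lambda\to\infty$, we obtain $Z\go Z+(\PP f,0)$ for all states $Z$ and all $f\in\cD$. In the general case, we apply the straight impulse and then add $\PP(f-\Div\Xi(q,\phi))$.
\end{proof}

\section{Global approximation along a return flow}\label{s4}
\subsection{Construction of the return flow}
The following lemma is a version of the construction in \cite{Co,CF,Gl}. We include the proof because our forces must have zero mean.

\begin{lemma}\label{lem:ret}
There is a smooth $b:[0,1]\to\cD$, compactly supported in $(0,1)\times\omega_0$, such that $b(1-s)=-b(s)$ and every path of $U=\PP b$ meets $\omega_0$. Moreover,
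\begin{equation}\label{euler}
U_s+\PP(U\cdot\nabla U)=\PP f^0,\qquad f^0=b_s+\curl b\times U\in\cD .
\end{equation}
\end{lemma}
\begin{proof}
Let $x\notin\omega_0$. We claim that $\{\PP b(x):b\in\cD\}=\R^3$. Suppose that $\xi$ is orthogonal to this space, and solve $\Delta\pi=\xi\cdot\nabla\delta_x$ on $\T$. Then $\int\nabla\pi\cdot b=-\xi\cdot\PP b(x)=0$ for $b\in\cD$, so $\nabla\pi$ is constant in $\omega_0$. Being harmonic, it is constant in $\T\setminus\{x\}$. But $\pi$ has a dipole singularity at $x$ unless $\xi=0$. This proves the claim.

Let $O$ be the set of points which some finite composition of flows of fields in $\PP\cD$ takes into $\omega_0$. It is open and contains $\omega_0$. If $x\in\overline O\setminus\omega_0$, the claim and the inverse function theorem show that such compositions take $x$ to every nearby point. Hence $x\in O$. By connectedness, $O=\T$.

By compactness, finitely many compositions suffice for all points. We run each of them and then its reverse, one after another, with smooth time cutoffs, during $(0,1/2)$. We extend $b$ by $b(1-s)=-b(s)$. Finally, \eqref{euler} follows from $U\cdot\nabla U=\curl U\times U+\nabla|U|^2/2$ and $\curl U=\curl b$. The mean of $f^0$ vanishes because that of the left side of \eqref{euler} does.
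\end{proof}

Let $\Phi$ be the flow of $U$, and write $D_s=\partial_s+U\cdot\nabla$. By compactness, there is $0\le\vartheta\in C_c^\infty(\omega_0)$ whose integral along every path is positive. Following \cite[Section~3.2]{TY}, we define the smooth clock $H$ by
\[
H(s,\Phi(s,x))=\int_0^s\vartheta(\Phi(s',x))\dd s'\Big/\int_0^1\vartheta(\Phi(s',x))\dd s' .
\]
Then $0\le H\le1$, $H(0)=0$, $H(1)=1$, and $D_sH$ vanishes outside the support of $\vartheta$.

\subsection{Transport of a homotopy}
\begin{lemma}\label{lem:prof}
Let $Z_0=(u_0,q_0)$ and $Z_1=(u_1,q_1)$ be compatible states. There is a smooth path of states $Y^0$ from $Z_0$ to $Z_1$ such that
\[
Y^0_s=\cG(U;Y^0)+\bP(f^1,\phi^1),\qquad 0\le s\le1 .
\]
Here $f^1$ and $\phi^1$ are smooth and supported in a fixed compact subset of $\omega_0$, and $f^1(s)\in\cD$.
\end{lemma}
\begin{proof}
Let $\Theta(\theta,x)\in\R^3\setminus\{0\}$ be a smooth homotopy from $q_0$ to $q_1$. For each $\theta\in[0,1]$ we solve
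\[
D_sQ=B(Q)\nabla U,\qquad Q(\theta;0,x)=\Theta(\theta,x).
\]
Along each path this is an ordinary differential equation which preserves $|Q|$. Thus $Q$ is smooth and has no zero. Since $U(1-s)=-U(s)$, the function $Q(\theta;1-s,x)$ solves the same equation and agrees with $Q$ at $s=1/2$. It follows that $Q(\theta;1,x)=\Theta(\theta,x)$. We set
\[
q(s,x)=Q\big(H(s,x);s,x\big).
\]
This field has no zero and goes from $q_0$ to $q_1$. It satisfies $D_sq=B(q)\nabla U+\phi^1$, where $\phi^1=(D_sH)\,\partial_\theta Q|_{\theta=H}$.

For the velocity, put $F=\Div(\cV(q)\nabla U)$. Let $m^+$ and $m^-$ solve
\begin{equation}\label{oneform}
D_sm+(\nabla U)^{\mathsf T}m=F,
\end{equation}
with $m^+(0)=u_0$ and $m^-(1)=u_1$. Define
\[
m=(1-H)m^++Hm^-+\vartheta(x)\,\mathbf a(s),
\]
where $\mathbf a(s)\in\R^3$ is chosen so that $\int m=\int u_0$ for all $s$. Compatibility gives $\mathbf a(0)=\mathbf a(1)=0$. The field $m$ solves \eqref{oneform} outside the support of $\vartheta$.

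Let $z=\PP m$, which goes from $u_0$ to $u_1$. The left side of \eqref{oneform} maps a gradient $\nabla\pi$ to $\nabla D_s\pi$. Moreover, $z\cdot\nabla U-(\nabla U)^{\mathsf T}z=\curl b\times z$. Therefore
\[
z_s+\PP(U\cdot\nabla z+z\cdot\nabla U)=\PP F+\PP f^1,
\]
with $f^1$ supported in a fixed compact subset of $\omega_0$. The mean of $z$ is constant and the other terms are divergences, so $f^1$ has zero mean. We take $Y^0=(z,q)$.
\end{proof}

\subsection{Elimination of the auxiliary forces}
\begin{proposition}\label{prop:glob}
If $Z_0$ and $Z_1$ are compatible states, then $Z_0\go Z_1$.
\end{proposition}
\begin{proof}
We apply Lemma~\ref{lem:fast} to the path of Lemma~\ref{lem:prof}, with $V=U$, $w=c=0$ and $F=\bP(f^1,\phi^1)$. Put $Z(t)=Y(t/\eps)+(\eps^{-1}U(t/\eps),0)$. By \eqref{shift} and \eqref{euler},
\[
Z_t=\cF(Z)+\bP G\quad\text{on }[0,\eps],\qquad G(t)=\big(\eps^{-2}f^0+\eps^{-1}f^1,\ \eps^{-1}\phi^1\big)(t/\eps).
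\]
We also have $Z(0)=Z_0$ and $\|Z(\eps)-Z_1\|_k\le C\sqrt\eps$.

Fix $\eps$, and divide $[0,\eps]$ by the points $t_j=j\eps/\ell$, $0\le j\le\ell$. Put $J(t)=\int_{t_j}^t\bP G$ on $[t_j,t_{j+1})$. As $\ell\to\infty$, $J$ tends to zero in $L^\infty X^{k+1}$. By Lemma~\ref{lem:ift}(i), the problem
\[
\tilde Z_t=\cF(\tilde Z-J)+\bP G,\qquad\tilde Z(0)=Z_0,
\]
has a solution which tends to $Z$ in $\EE([0,\eps])$.

On $[t_j,t_{j+1})$, the path $\tilde Z-J$ is a free solution starting at $\tilde Z(t_j)$. Adding $\bP\int_{t_j}^{t_{j+1}}G$ to its final value gives $\tilde Z(t_{j+1})$. By induction on $j$, all these solutions are smooth. For large $\ell$, each of the increments is covered by Proposition~\ref{prop:kick}. We replace them by chains, going backward from the last one and using the continuity of endpoints. The result is a chain of duration at most $2\eps$ which ends within $2C\sqrt\eps$ of $Z_1$.
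\end{proof}

\section{Local exact controllability to a trajectory}\label{s5}
In this section $\Zb=(\bar u,\bar q)$ is a smooth free solution on $[0,T]$. We put $\cL(t)=\cF'(\Zb(t))$, and denote by $S(t,t')$ the propagator of $R_t=\cL R$ on $X^k$. It is uniformly bounded, by Lemma~\ref{lem:lin}. We consider times such that
\[
0<\tau\le1,\qquad T/2\le t_0,\qquad t_1=t_0+\tau,\qquad t_0+2\tau\le T .
\]
All constants are independent of $t_0$ and $\tau$.

\subsection{An analytic estimate and control of the linearized system}
\begin{lemma}\label{lem:mode}
There are $\rho,C>0$ such that every Fourier mode $R_0=\hat R\,e^{i\xi\cdot x}$ in the complexification of $X^k$ satisfies
\[
\|S(t_1,t_0)R_0\|_k\le Ce^{C/\tau-\rho|\xi|}\|R_0\|_k .
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:ift}(iv), $\cL^\zeta(t)=\cF'(\Zb(t,\cdot+\zeta))$ extends holomorphically to a ball of $\zeta\in\mathbb C^3$ independent of $t\in[T/2,T]$. On a smaller ball, $\cL^\zeta-\cL$ has norm at most $C|\zeta|$ from $X^{k+1}$ to $X^{k-1}$. Put $\theta(t)=(t_1-t)/\tau$ and consider
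\begin{equation}\label{tr}
R^\zeta_t=\cL^{\theta(t)\zeta}(t)R^\zeta-\tau^{-1}\zeta\cdot\nabla R^\zeta,\qquad R^\zeta(t_0)=e^{i\xi\cdot\zeta}R_0 .
\end{equation}
Let $|\zeta|<2\rho$, with $\rho$ small. By \eqref{g1}, \eqref{g2} and Young's inequality, the operator in \eqref{tr} satisfies \eqref{coer} with $\eps=1$ and $M=C\tau^{-2}$. Lemma~\ref{lem:lin} gives a unique solution, and
\[
\|R^\zeta(t_1)\|_k\le Ce^{C/\tau}|e^{i\xi\cdot\zeta}|\,\|R_0\|_k .
\]
This solution is holomorphic in $\zeta$, since it is obtained by inverting a holomorphic family of isomorphisms. For real $\zeta$, it is the translate of $S(t,t_0)R_0$ by $\theta(t)\zeta$. Hence $R^\zeta(t_1)=S(t_1,t_0)R_0$ for real $\zeta$, and therefore for complex $\zeta$ as well. We choose $\zeta=i\rho\xi/|\xi|$, or $\zeta=0$ if $\xi=0$.
\end{proof}

We shall use the classical propagation of smallness for analytic functions, in the following form \cite{Ve,AEWZ}.

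\begin{lemma}\label{lem:small}
Let $E\subset\T$ be a ball and $\rho'>0$. There are $C>0$ and $\varsigma\in(0,1)$ with the following property. If $\|\partial^\alpha\Psi\|_{L^\infty(\T)}\le M|\alpha|!\,(\rho')^{-|\alpha|}$ for all $\alpha$, then
\[
\|\Psi\|_{L^\infty(\T)}\le CM^{1-\varsigma}\|\Psi\|_{L^1(E)}^{\varsigma}.
\]
\end{lemma}

\begin{proposition}\label{prop:imp}
There is $C_1>0$ such that the following holds. If $R_0\in X^k$ has a velocity component of zero mean, there are $\Gamma_0\in C_c^\infty(\omega_0;\R^{3\times3})$ and $\phi\in C_c^\infty(\omega_0;\R^3)$ with
\[
\|\Gamma_0\|_{H^{k+5}}+\|\phi\|_{H^{k+5}}\le e^{C_1/\tau}\|R_0\|_k,\qquad
\big\|S(t_1,t_0)\big(R_0+\bP(\Div\Gamma_0,\phi)\big)\big\|_k\le e^{-1/\tau}\|R_0\|_k .
\]
\end{proposition}
\begin{proof}
We identify $(X^k)'$ with $H_\sigma^{-k}\times H^{-k-1}$ through the $L^2$ pairing. For $y_1\in(X^k)'$, put
\[
y=(y_u,y_q)=S(t_1,t_0)^*y_1,\qquad\Psi=(\nabla y_u,y_q).
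\]
By Lemma~\ref{lem:mode}, $|\hat y(\xi)|\le C(1+|\xi|)^{k+1}e^{C/\tau-\rho|\xi|}\|y_1\|$. Thus $\Psi$ satisfies the hypothesis of Lemma~\ref{lem:small}, with $\rho'=\rho/2$ and $M=Ce^{C/\tau}\|y_1\|$. Take $\chi\in C_c^\infty(\omega_0)$ equal to one on a ball $E$. Then
\[
\|\Psi\|_{L^1(E)}^2\le C\|\chi\Psi\|_{H^{k+5}}\|\chi\Psi\|_{H^{-k-5}}\le CM\|\chi\Psi\|_{H^{-k-5}} .
\]
The velocity component of $R_0$ has zero mean, so $|(y,R_0)|\le C\|\Psi\|_{L^\infty}\|R_0\|_k$. Lemma~\ref{lem:small} and Young's inequality yield
\[
|(y,R_0)|\le\Big(\tfrac12e^{-1/\tau}\|y_1\|+e^{C/\tau}\|\chi\Psi\|_{H^{-k-5}}\Big)\|R_0\|_k .
\]

We apply the Hahn--Banach theorem to the functional $(y_1,\chi\Psi)\mapsto(y,R_0)$. It gives $R_1\in X^k$ and $(\Gamma',\phi')\in H^{k+5}$, of norms at most $\frac12e^{-1/\tau}\|R_0\|_k$ and $e^{C/\tau}\|R_0\|_k$, such that
\[
(y,R_0)=(y_1,R_1)+(\chi\nabla y_u,\Gamma')-(\chi y_q,\phi')\qquad\text{for all }y_1 .
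\]
This means that $S(t_1,t_0)\big(R_0+\bP(\Div(\chi\Gamma'),\chi\phi')\big)=R_1$. It remains to mollify $\Gamma'$ and $\phi'$.
\end{proof}

\subsection{Realization of a small force by the couple}
\begin{lemma}\label{lem:step}
There are $\eta_0,C>0$ with the following property. Let $0<\eta\le\eta_0$ and $6\eta^{2/3}<\tau$. Let $R_0\in X^k$ be smooth, let $\Gamma_0,\phi$ be smooth and compactly supported in $\omega_0$, and assume that
\[
\max\{\|R_0\|_k,\ \|\Gamma_0\|_{H^{k+5}},\ \|\phi\|_{H^{k+5}}\}\le\eta .
\]
Then there are $t_1'\in[t_1,t_0+2\tau]$ and a smooth solution $Z$ of \eqref{ext} on $[t_0,t_1']$, with $c\in C_c^\infty((t_0,t_1')\times\omega_2)$ and $Z(t_0)=\Zb(t_0)+R_0$, such that
\begin{gather}
\|c\|_{L^1H^{k+1}}+[Z-\Zb]\le C\eta^{1/27},\label{st1}\\
\big\|(Z-\Zb)(t_1')-S(t_1,t_0)\big(R_0+\bP(\Div\Gamma_0,\phi)\big)\big\|_k\le C\eta^{10/9}.\label{st2}
\end{gather}
\end{lemma}
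\begin{proof}
We first build a chain of duration $\tau$. Put
\[
\Gamma=\Gamma_0-\Xi(\bar q(t_0),\phi),\qquad\lambda=\eta^{4/9},\qquad\theta=\eta^{2/3},
\]
and define $b_i$, $w_i$ and $\psi_\Gamma$ by \eqref{wi}. We have $\|\Gamma\|_{H^{k+5}}\le C\eta$. At the time $t_0$ we apply the straight impulse \eqref{straight}, and then add $\curl\psi_\Gamma$ by Lemma~\ref{lem:loop}. Since $\|\Xi(q,\phi)-\Xi(\bar q,\phi)\|_{H^{k+1}}\le C\|q-\bar q\|_{H^{k+1}}\|\phi\|_{H^{k+1}}$, the difference from $\Zb(t_0)$ becomes
\begin{equation}\label{R0p}
R_0'=R_0+\big(\PP\Div\Xi(\bar q(t_0),\phi)+\curl\psi_\Gamma,\ \phi\big)+O(\eta^2).
\end{equation}
Here and below, remainders are measured in $X^k$.

Let $w(t)$ take the six values $\pm(2\theta)^{-1/2}w_i$ on six consecutive intervals of length $\theta$ starting at $t_0$, and let $w=0$ afterwards. Then
\begin{equation}\label{wprop}
\|w(t)\|_{H^{k+4}}\le C\eta^{1/9},\qquad\int w\dd t=0,\qquad\int\cQ(w)\dd t=\sum_i\cQ(w_i).
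\end{equation}
By \eqref{shift}, the path $\Zb+R+(w,0)$ is free between the jumps of $w$ provided that
\begin{equation}\label{Req}
R_t=\cL R+F+\cN(R)+\big(\cG(w;\Zb+R)-\cG(w;\Zb)\big),\qquad F=\cG(w;\Zb)-\cQ(w).
\end{equation}
We solve this equation on $[t_0,t_1]$ with $R(t_0)=R_0'$. We have $\|R_0'\|_k\le C\eta$ and
\[
\|F\|_{L^1X^{k+2}}\le C\theta\eta^{1/9}=C\eta^{7/9}.
\]
Near zero, the last term of \eqref{Req} is Lipschitz from $L^\infty X^k$ to $L^2X^{k-1}$, with constant $C\theta^{1/2}\eta^{1/9}=C\eta^{4/9}$. By \eqref{quad}, \eqref{linest} and the contraction principle, there is a solution with $[R]\le C\eta^{7/9}$. The last two terms of \eqref{Req} then contribute at most $C(\eta^{14/9}+\eta^{11/9})$, so that
\[
R(t_1)=S(t_1,t_0)R_0'+\int_{t_0}^{t_0+6\theta}S(t_1,t)F(t)\dd t+O(\eta^{11/9}).
\]

For fixed $F_*\in X^{k+2}$, the difference $S(t,t_0)F_*-F_*$ solves the linear equation with source $\cL F_*$ and zero initial value. Its norm in $X^k$ is therefore at most $C(t-t_0)\|F_*\|_{k+2}$. In the integral we may thus replace $S(t_1,t)$ by $S(t_1,t_0)$. We may also replace $\Zb(t)$ by $\Zb(t_0)$. The two errors are $O(\theta\eta^{7/9})=O(\eta^{13/9})$. As $\cG$ is linear in $w$, \eqref{wprop} gives
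\[
R(t_1)=S(t_1,t_0)\Big(R_0'-\sum_i\cQ(w_i)\Big)+O(\eta^{11/9}).
\]
We now use \eqref{R0p} and \eqref{alg}, in which $\lambda^{-2}\cQ(b_i)=O(\eta^{10/9})$. We find
\[
R(t_1)=S(t_1,t_0)\big(R_0+\bP(\Div\Gamma_0,\phi)\big)+O(\eta^{10/9}).
\]

The free pieces are smooth, one after another, by Lemma~\ref{lem:ift}(ii). Each of the seven jumps of $w$ is the curl of a field supported in $\omega_1$ and of size $O(\eta^{1/9})$ in $H^{k+1}$. Lemma~\ref{lem:loop} produces it at a cost $O(\eta^{1/27})$. The constants of that lemma are uniform here. Indeed, we can fix a smooth frame for $\bar q/|\bar q|$ on $[0,T]\times\overline{\omega_2}$, and obtain frames for nearby directors by the Gram--Schmidt process.

The first two impulses cost $O(\eta^{1/3})$. During any of these impulses, the state moves in $X^k$ by at most a constant times the cost. On the free pieces, the difference from $\Zb$ is $O(\eta^{1/9})$ in the norm $[\,\cdot\,]$.

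Finally, we apply Lemma~\ref{lem:real} with $\delta=\eta^2$. This shifts time by at most $\delta$, which changes $\Zb$ by $O(\delta)$ in $X^{k+1}$. Estimates \eqref{st1} and \eqref{st2} follow.
\end{proof}

\subsection{Local exact controllability of the nonlinear system}
\begin{theorem}\label{thm:loc}
There is $\delta_0>0$ with the following property. Let $Z_*$ be a state with the same momentum as $\Zb$ and $\|Z_*-\Zb(T/2)\|_k\le\delta_0$. Then \eqref{ext} has a solution on $[T/2,T]$ in the class \eqref{strong}, with $c\in L^1H^{k+1}$ supported in $\overline{\omega_2}$ and $Z(T/2)=Z_*$. For some $T_1<T$, both $Z$ and $c$ are smooth on $[T/2,T_1)$, while $Z=\Zb$ and $c=0$ on $[T_1,T]$. The control vanishes near $T/2$.
\end{theorem}
\begin{proof}
Let $\Lambda=10C_1+9$. For a small $\tau_0>0$, define
\[
\tau_j=\tau_0\Big(\frac{\Lambda}{\Lambda+1/2}\Big)^j,\qquad \eta_j=e^{-(\Lambda-C_1)/\tau_j},\qquad \delta_0=e^{-\Lambda/\tau_0}.
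\]
The choice of $\Lambda$ gives $\eta_j^{10/9}=e^{-(\Lambda+1)/\tau_j}$. We take $\tau_0\le1$ so small that $2\sum_j\tau_j<T/2$, and that $\eta_j\le\eta_0$ and $6\eta_j^{2/3}<\tau_j$ for all $j$.

We construct times $s_0=T/2<s_1<\cdots$ and a smooth solution such that
\begin{equation}\label{ind}
\|(Z-\Zb)(s_j)\|_k\le e^{-\Lambda/\tau_j}.
\end{equation}
This holds for $j=0$. Suppose that it holds for some $j$. Momentum is conserved, so Proposition~\ref{prop:imp} applies to $R_0=(Z-\Zb)(s_j)$, with $t_0=s_j$ and $\tau=\tau_j$. It gives $\Gamma_0$ and $\phi$ of size at most $\eta_j$. Lemma~\ref{lem:step} continues the solution to a time $s_{j+1}\le s_j+2\tau_j$, and
\[
\|(Z-\Zb)(s_{j+1})\|_k\le e^{-(\Lambda+1)/\tau_j}+C\eta_j^{10/9}=(1+C)\,e^{-(\Lambda+1)/\tau_j}.
\]
We decrease $\tau_0$ so that $1+C\le e^{1/(2\tau_0)}$. The right side is then at most $e^{-(\Lambda+1/2)/\tau_j}=e^{-\Lambda/\tau_{j+1}}$. This proves \eqref{ind}.

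Let $T_1=\lim s_j<T$. The series $\sum_j\eta_j^{1/27}$ converges. By \eqref{st1}, $c\in L^1H^{k+1}$ and $Z-\Zb\in L^2X^{k+1}$ on $(T/2,T_1)$, and $Z-\Zb\to0$ in $X^k$ as $t\to T_1$. In particular, $|q|$ is bounded below, and the equation gives $Z_t\in L^1X^{k-1}$. Setting $Z=\Zb$ and $c=0$ on $[T_1,T]$ completes the proof.
\end{proof}

\section{The global arguments}
\subsection{Global approximation}
\begin{proof}[Proof of Theorem~\ref{thm:app}]
By Lemma~\ref{lem:lift} and the continuity of $q\mapsto q/|q|$ in $H^{k+1}$, it is enough to prove the statement for \eqref{ext}. Let $Z_0$ and $Z_1$ be compatible states. By Lemma~\ref{lem:ift}, there are $T_0>0$ and a neighborhood $\mathcal W$ of $Z_1$ in $X^k$ with the following property: every state in $\mathcal W$ starts a smooth free solution on $[0,T_0]$ which stays within $\delta$ of $Z_1$.

Suppose that a smooth solution has been constructed from $Z_0$ up to a time $t\in[0,T)$. Its current state is compatible with $Z_1$. By Proposition~\ref{prop:glob} and Lemma~\ref{lem:real}, we can steer it into $\mathcal W$ by some time $t'<T$. We then let it evolve freely for the time $\min\{T_0,T-t'\}$.

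After finitely many repetitions, the time $T$ is reached at the end of a free piece, and $\|Z(T)-Z_1\|_k\le\delta$. The control belongs to $C_c^\infty((0,T)\times\omega_2)$, and the solution is smooth by Lemma~\ref{lem:ift}(ii).
\end{proof}

\subsection{Global exact controllability}
\begin{proof}[Proof of Theorem~\ref{thm:ex}]
A strong solution conserves $\int u$, and its director is continuous on $[0,T]\times\T$. Its initial and final states are therefore compatible. The same is true of the reference, so (b) implies (a).

Assume (a). By Lemma~\ref{lem:lift}, $\Zb=(\bar u,\bar n)$ is a free solution of \eqref{ext}. Let $\delta_0$ be given by Theorem~\ref{thm:loc}. The preceding proof, applied on $[0,T/2]$, gives a smooth solution of \eqref{ext} which starts at $(u_0,n_0)$ and ends within $\delta_0$ of $\Zb(T/2)$. We continue it by Theorem~\ref{thm:loc}. Lemma~\ref{lem:lift} turns it into a strong solution of \eqref{EL} with all the stated properties.
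\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We may assume that $0\in D$. Write $u_0=\curl\psi$ with $\psi\in C^\infty(\overline D)$, and extend $\psi$ smoothly with compact support. This extends $u_0$ to a divergence-free field of zero mean. Extend $n_0$ to a smooth unit field on a convex neighborhood $D'$ of $\overline D$. Take $\chi\in C_c^\infty(D';[0,1])$ equal to one on $\overline D$. The field $n_0(\chi(x)x)$ agrees with $n_0$ on $\overline D$ and is constant outside $D'$.

On a sufficiently large torus, these two fields form a state. It is compatible with $(0,e)$, because $n_0(s\chi(x)x)$, $0\le s\le1$, is a homotopy to a constant. We apply Theorem~\ref{thm:ex} with the reference $(0,e)$ and $\omega=\T\setminus\overline D$, and restrict the solution to $D$.
\end{proof}

\end{document}
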